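\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Real}{\mathop{\rm Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathfrak F}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
2020 Mathematics Subject Classification 11M41, 11M26, 11E45

\begin{center}
{\bf\large On the zeros of linear combinations of L-functions\\ in short intervals of the critical line}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a positive proportion of the zeros of the Davenport--Heilbronn function with ordinates in $(T,T+T^{\theta})$ lie on the critical line, for every $\theta>27/82$ and all large $T$. The same holds for every real linear combination of Hardy functions of Dirichlet characters and, when $\theta>2/3$, of holomorphic newforms. The proportion obtained depends on $\theta$ alone. We also treat Epstein zeta-functions, and almost all intervals of length $T^\varepsilon$.
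\end{abstract}

\begin{center}{\bf\Large 1. Introduction}\end{center}

A.~Selberg \cite{S42} showed that $\zeta(1/2+it)$ has $\gg H\log T$ zeros in every interval $(T,T+H)$ with $H=T^{1/2+\varepsilon}$. A.A.~Karatsuba \cite{K84} reduced the length to $H=T^{27/82+\varepsilon}$. Both proofs use the Euler product.

The classical example of a Dirichlet series with a functional equation and no Euler product is the Davenport--Heilbronn function. It is a linear combination of two Dirichlet L-functions modulo $5$, and the Riemann hypothesis is false for it. Karatsuba \cite{K90}, \cite{K93} proved that it has at least $H(\log T)^{1/2-o(1)}$ critical zeros in the same intervals of length $T^{27/82+\varepsilon}$. A bound of this strength is stated for slightly shorter intervals in \cite{RKA}. Related problems for linear combinations are studied in \cite{Gr}, \cite{GD} and \cite{Tam}. The total number of zeros in such a range has order $H\log T$, and to our knowledge no lower bound of this order has been obtained in Karatsuba's intervals.

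For $H=T$ much more is known. E.~Bombieri and D.~Hejhal \cite{BH} observed that at most heights one term of a linear combination is much larger than all the others. Under the Riemann hypothesis and a spacing hypothesis for the terms, they deduced that almost all zeros are critical. Selberg \cite{S99} combined this dominance with his mollifier and obtained unconditionally a proportion $\gg1/m$ for a combination of $m$ Dirichlet L-functions. I.S.~Rezvyakova \cite{R} gave a full account of his method and proved the same bound for L-functions of complex class group characters. Recently Y.~Lamzouri \cite{La} obtained the proportion $31\%$ for combinations of two Dirichlet L-functions.

Here we prove the bound $\gg H\log T$ for linear combinations in Karatsuba's range. In degree two we prove it for $H=T^{2/3+\varepsilon}$, which is the range of A.~Good's mean value theorem \cite{Go}. Our constant does not decrease with $m$.

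We take from \cite{S99} and \cite{R} the detection of sign changes at heights where one term dominates, and a mollifier whose cut-off is constant on an initial segment. Their value distribution argument rests on a zero density theorem. We replace it by one-sided comparisons with a short sum over primes, in the spirit of M.~Radziwi\l\l\ and K.~Soundararajan \cite{RS}. Then everything follows from a single mean value estimate, and it is enough to prove that estimate in short intervals. To remove the factor $1/m$ we show that the sums over primes remain Gaussian under the mollified measures; for other weighted central limit theorems see \cite{BELP}.

In \S3 the theorems are deduced from five estimates, which are proved in \S4 and \S5. The mean value estimate is stated in \S4 and proved in \S6.

\begin{center}{\bf\Large 2. Definitions and statement of the main results}\end{center}

By a \emph{primitive function} we mean the L-function of a primitive Dirichlet character modulo $q\ge1$ (degree $d=1$), or that of a holomorphic newform of weight $k\ge1$, level $q$ and any character (degree $d=2$). By the theorems of Deligne and Deligne--Serre,
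$$
L(s)=\sum_{n\ge1}\frac{\lambda(n)}{n^s}=\prod_p\prod_{\nu\le d}\Bigl(1-\frac{\alpha_\nu(p)}{p^s}\Bigr)^{-1},\qquad|\alpha_\nu(p)|\le1,\quad\Real s>1.
$$
The functional equation is $L(s)=\mathcal X(s)\overline{L(1-\bar s)}$. Choose a continuous real $\Theta$ with $\mathcal X(1/2+it)=e^{-2i\Theta(t)}$. The \emph{Hardy function} $Z(t)=e^{i\Theta(t)}L(1/2+it)$ is real.

Let $L_1,\dots,L_m$ be distinct primitive functions. The prime number theorem for Dirichlet and Rankin--Selberg L-functions (see \cite[Ch.~5]{IK}) gives constants $b_{jj'}$ such that
\begin{equation}\label{orth}
\sum_{p\le x}\frac{\lambda_j(p)\overline{\lambda_{j'}(p)}}p=\mathbf 1_{j=j'}\log\log x+b_{jj'}+o(1).
\end{equation}
For non-zero real $c_j$ put
$$
\FF(t)=\sum_{j=1}^mc_jZ_j(t),
$$
and let $N_0(T,H)$ be the number of zeros of odd order of $\FF$ in $(T,T+H)$.

\begin{theorem}
Let $27/82<\theta<1$ if all $L_j$ have degree one, and $2/3<\theta<1$ otherwise. Put $H=T^\theta$. For every $\varepsilon>0$ there is $R=R(\theta,\varepsilon)$ with the following property. If $T\ge T_0(\FF,\theta,\varepsilon)$, then $\FF$ changes sign within distance $R/\log T$ of every $t\in[T,T+H]$ outside a set of measure at most $\varepsilon H$. In particular, for all large $T$,
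\begin{equation}\label{main}
N_0(T,H)\ge c\,H\log T,
\end{equation}
where $c>0$ depends only on $\theta$.
\end{theorem}

The number $27/82$ may be replaced by $(k+l)/(2k+2)$ for any exponent pair $(k,l)$. On the critical line the Davenport--Heilbronn function is a non-vanishing multiple of $Z_\chi\pm Z_{\bar\chi}$, where $\chi$ is a complex character modulo $5$ (see \cite[\S10.25]{Ti}). Thus \eqref{main} gives the true order of the number of its critical zeros in $(T,T+H)$.

\begin{theorem}
Suppose that all $L_j$ have degree one, and let $0<\theta'<\theta<1$. If $T_1$ is large, then \eqref{main} holds with $H=T^\theta$ and $c=c(\theta,\theta')>0$ for all $T\in[T_1,2T_1]$ outside a set of measure at most $T_1^{1-\theta'}$.
\end{theorem}

\begin{theorem}
Let $Q$ be a positive definite integral binary quadratic form whose discriminant is fundamental and has at least three classes in each genus. Let $2/3<\theta<1$. For all large $T$ the Epstein zeta-function of $Q$ has $\gg_{Q,\theta}T^\theta\log T$ zeros $1/2+it$ of odd order with $T<t<T+T^\theta$.
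\end{theorem}

By Siegel's bound for the class number, Theorem 3 excludes only finitely many fundamental discriminants.

Below, $o(1)$ and all limits refer to $T\to\infty$. Implied constants may depend on all fixed data unless we say otherwise. The letter $C$ denotes a sufficiently large constant, not always the same, and $B$ an arbitrarily large fixed number.

\begin{center}{\bf\Large 3. Detection of sign changes}\end{center}

Let $\delta\le\theta/100$ be the positive number supplied by Lemma \ref{mv} in \S4. It does not depend on the $L_j$. Put
$$
r=\delta/4,\qquad\ell=r\log T,\qquad\LL=\log\log T,\qquad y=T^{1/\LL^3}.
$$
Fix a real $g\in C_c^\infty(-1,1)$ with $g=1$ on $[-1/2,1/2]$. Fix also an even function $\varphi\ge0$ with $\varphi(0)>0$ and $\int\varphi=1$, such that $\hat\varphi(x)=\int\varphi(u)e^{-iux}du$ lies in $C_c^\infty(-1,1)$. It is entire, and
\begin{equation}\label{decay}
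\varphi(u+iv)\ll e^{|v|}(1+|u|)^{-B}.
\end{equation}
For fixed $A\ge2$ put $\varphi_A(u)=A^{-1}\varphi(u/A)$.

Write $L_j(s)^{-1/2}=\sum\beta_j(n)n^{-s}$, so that $|\beta_j(n)|\le1$. Define
$$
\eta_j(t)=\sum_n\frac{\beta_j(n)}{n^{1/2+it}}\,g\Bigl(\frac{\log n}\ell\Bigr),\qquad f_j(t)=Z_j(t)|\eta_j(t)|^2.
$$
Let $I_j(t)$, $J_j(t)$ and $M_j(t)$ be the integrals of
$$
f_j(t+u/\ell),\qquad|f_j(t+u/\ell)|,\qquad f_j(t+u/\ell)^2,
$$
respectively, against the probability measure $d\mu=\varphi_A(u)\,du$. Finally, put
$$
P_j(t)=\sum_{p\le y}\frac{\lambda_j(p)}{p^{1/2+it}},\qquad\xi(t)=\Bigl(\frac{\Real P_j(t)}{\sqrt{\LL/2}}\Bigr)_{j\le m}.
$$

Fix a smooth $w\ge0$ with integral $1$ and support in $[-1,2]$. We write $\av{G}=\int G(T+Hx)w(x)\,dx$, and the probability of a set of values of $t$ refers to this average. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^m$. We shall prove the following statements.

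\begin{itemize}
\item[(A)] $J_j(t)\ge1-o(1)$ uniformly for $T/2\le t\le2T$.
\item[(B)] The distribution of $\xi$ tends to $\gamma$. For fixed $u$, $\xi(t+u/\ell)-\xi(t)\to0$ in probability.
\item[(C)] With probability $1-o(1)$ we have $|Z_j|\le\LL^Ce^{\Real P_j}$ and $|\eta_j|^2\le\LL^Ce^{-\Real P_j}$.
\item[(D)] $\limsup\av{\mathbf 1_{\mathcal D}(\xi)M_j}\le C_0\gamma(\mathcal D)$.
\item[(E)] $\limsup\av{\mathbf 1_{\mathcal D}(\xi)I_j^2}\le C_0A^{-1/2}\gamma(\mathcal D)$.
\end{itemize}
Here $\mathcal D$ is any fixed closed subset of $\mathbb R^m$, and $C_0\ge1$ depends only on $r$, $g$ and $\varphi$.

\begin{proof}[Proof of Theorems 1 and 2]
Let $0<\varepsilon<1$. Take $A=(4C_0/\varepsilon)^2$ and $b=\varepsilon/(300C_0)$, and choose $R_0$ with $\mu\{|u|>R_0\}<b$. These choices do not depend on $\FF$. Next choose $\kappa>0$ so small that the disjoint sets
$$
\mathcal D_j=\{x\in\mathbb R^m:\ x_j\ge x_{j'}+\kappa\text{ for all }j'\ne j\}
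$$
have total Gaussian measure at least $1-\varepsilon$.

Fix $j$ and consider those $t$ for which $\xi(t)\in\mathcal D_j$. By (D), (E) and Chebyshev's inequality, after removing a set of probability at most $2\varepsilon\gamma(\mathcal D_j)+o(1)$ we have $|I_j(t)|\le1/2$ and $M_j(t)\le C_0/\varepsilon$. By (A), the positive and negative parts of $f_j(t+u/\ell)$ then have $\mu$-integrals $(J_j\pm I_j)/2\ge1/5$. Cauchy's inequality gives, for each sign,
\begin{equation}\label{both}
\mu\{u:\ \pm f_j(t+u/\ell)>1/10\}\ge\frac1{100M_j(t)}\ge3b.
\end{equation}

Put $e_j=c_j^{-1}\FF|\eta_j|^2-f_j$. A translation of $t$ by $u/\ell$, with $u$ fixed, changes probabilities by $o(1)$. Hence (B) and (C) show that, for fixed $u$ and for $t$ as above outside a set of probability $o(1)$,
\begin{equation}\label{small}
e_j(t+u/\ell)\ll\LL^C\exp\bigl(-\tfrac\kappa2\sqrt{\LL/2}\bigr)=o(1).
\end{equation}
We integrate in $u$ by dominated convergence. After removing a further set of $t$ of probability $o(1)$, we obtain $\mu\{u:|e_j(t+u/\ell)|\ge1/10\}<b$. Together with \eqref{both}, this shows that $\FF$ takes both signs on $[t-R_0/\ell,t+R_0/\ell]$.

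Summing over $j$ and using (B), we find that this conclusion fails with probability at most $3\varepsilon+o(1)$. Choose $w\ge1/2$ on $[0,1]$. The exceptional $t\in[T,T+H]$ then have measure at most $7\varepsilon H$ for large $T$. Renaming $\varepsilon$ gives the first assertion of Theorem 1. A given zero serves a set of $t$ of measure at most $2R_0/\ell$, so \eqref{main} follows on taking $\varepsilon=1/14$.

For Theorem 2 the argument is the same, with $T$ restricted to the set on which Lemma \ref{mv} holds for all the $L_j$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Let $\mathcal C$ be the class of $Q$ in the class group $\mathcal G$. The Epstein zeta-function is a constant multiple of $\sum_\psi\bar\psi(\mathcal C)L(s,\psi)$, summed over the characters of $\mathcal G$. All the terms $L(s,\psi)$ satisfy the same functional equation. For real $\psi$, the function $L(s,\psi)$ is a product of two primitive functions of degree one. For non-real $\psi$ it is a primitive function of degree two, and it determines the pair $\{\psi,\bar\psi\}$.

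Some non-real $\psi$ has $\Real\psi(\mathcal C)\ne0$. Otherwise every non-trivial character of $\mathcal G^2$ would equal $-1$ at $\mathcal C^2$, which contradicts orthogonality because $|\mathcal G^2|\ge3$. Let $L_1=L(s,\psi)$ for such a $\psi$, and let $L_2,\dots,L_m$ be the other primitive functions that occur.

The Hardy function of the Epstein zeta-function is then $c_1Z_1$, with $c_1\ne0$, plus a real polynomial in $Z_2,\dots,Z_m$. By (B) and (C), the bound \eqref{small} holds with $j=1$ and $\kappa=1$ when $\xi(t)$ lies in $\mathcal D=\{x_1\ge1,\ x_2,\dots,x_m\le0\}$. Apply the preceding argument with $\varepsilon=1/4$ and $w$ supported in $(0,1)$. It gives a sign change within $R_0/\ell$ of $t$ with probability at least $\gamma(\mathcal D)/2-o(1)$, and the theorem follows.
\end{proof}

\begin{center}{\bf\Large 4. The proof of (A) and the reduction to diagonal terms}\end{center}

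From now on we drop the index $j$. Let $T/2\le t\le2T$, $s=1/2+it$ and $N=N(t)=\sqrt q\,(t/2\pi)^{d/2}$. When $L=\zeta$, the contour shifts in this section cross its pole. The residues are $O(T^{-B})$ by \eqref{decay}.

For $x>0$ with $\log x\ll\log T$, move $u$ to the line $\mathop{\rm Im}u=-\ell$ and integrate the Dirichlet series term by term. This gives
\begin{equation}\label{band}
\int L(s+iu/\ell)\,x^{-iu/\ell}\varphi_A(u)\,du=\sum_n\frac{\lambda(n)}{n^s}\,\hat\varphi\Bigl(\frac{A\log nx}\ell\Bigr)+O(T^{-B}).
\end{equation}
The Dirichlet series $L\eta^2$ has first coefficient $1$, and its coefficients vanish for $1<n\le e^{\ell/2}$. Since $A\ge2$, it follows from \eqref{band} that
$$
\int L(s+iu/\ell)\,\eta(t+u/\ell)^2\varphi_A(u)\,du=1+o(1).
$$
Taking absolute values proves (A).

For $|\Real z|\le1/\ell$ and $|z|\le T^{1/10}$, Stirling's formula and the convexity bound give
\begin{equation}\label{stir}
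\mathcal X(s+z)=\mathcal X(s)N^{-2z}\Bigl(1+O\Bigl(\frac{1+|z|^2}T\Bigr)\Bigr),\qquad L(s+z)\ll T^{3/5}.
\end{equation}
So in $I(t)$ we may replace $e^{i\Theta(t+u/\ell)}$ by $e^{i\Theta(t)}N^{iu/\ell}$. Write $\beta^*(a)=\beta(a)g(\log a/\ell)$. By \eqref{band} we have $|I(t)|=|D_1(t)|+o(1)$, where
$$
D_1(t)=\sum_{a,b}\frac{\beta^*(a)\overline{\beta^*(b)}}{a^{1/2+it}\,b^{1/2-it}}\sum_n\frac{\lambda(n)}{n^{1/2+it}}\,\hat\varphi\Bigl(\frac A\ell\log\frac{na}{Nb}\Bigr).
$$

Next put $\Psi(z)=\varphi(iz)/\varphi(0)$ and $\mathcal V(x)=\frac1{2\pi i}\int_{(r)}e^{-zx}\Psi(z)\frac{dz}z$. The function $\mathcal V$ is real and smooth, equals $1$ for $x\le-1$, and vanishes for $x\ge1$. Let
$$
D_0(t)=\sum_n\frac{\lambda(n)}{n^s}\,\mathcal V\Bigl(\frac{\log(n/N)}\ell\Bigr)=\frac1{2\pi i}\int_{(1)}L(s+z)N^z\Psi(\ell z)\frac{dz}z.
$$
Move the line to $\Real z=-1/\ell$ and apply the functional equation and \eqref{stir}. We obtain $L(s)=D_0+\mathcal X(s)\overline{D_0}+O(T^{-1/3})$. Therefore
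\begin{equation}\label{afe}
|Z|\le2|D_0|+O(T^{-1/3}),\qquad|f|\le2|D_0\eta^2|+o(1).
\end{equation}

Call a smooth function $W(x,t)$ on $(0,\infty)\times[T/2,2T]$ \emph{admissible} if it vanishes for $x>T^{d/2+\delta}$ and $(x\partial_x)^\nu(t\partial_t)^{\nu'}W\ll_{\nu,\nu'}1$ for all $\nu,\nu'\ge0$. The weights of $n$ in $D_0$ and $D_1$ are admissible.

\begin{lemma}\label{mv}
Let $27/82<\theta<1$ if $d=1$, and $2/3<\theta<1$ if $d=2$. Let $\delta>0$ be sufficiently small in terms of $\theta$. Then, for admissible $W_1,W_2$ and positive integers $a,b\le T^\delta$,
$$
\av{\sum_{an_1\ne bn_2}\frac{\lambda(n_1)\overline{\lambda(n_2)}}{\sqrt{n_1n_2}}\,W_1(n_1,t)\overline{W_2(n_2,t)}\Bigl(\frac{an_1}{bn_2}\Bigr)^{-it}}\ll T^{-\delta}.
$$
If $d=1$, $0<\theta'<\theta<1$ and $\delta$ is small in terms of $\theta,\theta'$, the same holds for all $T\in[T_1,2T_1]$ outside a set of measure $o(T_1^{1-\theta'})$ which does not depend on $a,b,W_1,W_2,w$. In all cases the bound is uniform under translations of $w$ by at most $1$.
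\end{lemma}

Let $X(p)$ be independent random variables, uniform on the unit circle, and extend $X$ completely multiplicatively. A bold letter will denote the result of replacing each $n^{-it}$ by $X(n)$ and each $n^{it}$ by $\overline{X(n)}$, with $N=N(t)$ left unchanged.

Call a sum $G(t)=\sum c(a,b)(a/b)^{-it}$ \emph{short} if $a$, $b$ and $\sum|c(a,b)|$ are at most $T^{o(1)}$. If $G$ is short and $D$ is one of $1$, $\eta^2$, $D_0$, $D_0\eta^2$, $D_1$, then
\begin{equation}\label{transfer}
\av{G|D|^2}=\av{\E\,\mathbf G|\mathbf D|^2}+o(1).
\end{equation}
To see this, expand $G$ and the mollifiers. This produces twists $(a/b)^{-it}$ with $a,b\le T^{2r+o(1)}$, whose coefficients have total size at most $T^{2r+o(1)}$. The diagonal terms give the expectation. The others contribute $O(T^{2r-\delta+o(1)})$, by Lemma \ref{mv} in the last three cases and by integration by parts in the first two.

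\begin{center}{\bf\Large 5. Estimation of the diagonal terms\\ for the proof of (B)--(E)}\end{center}

The vector $\boldsymbol\xi$ is a sum of independent centred terms, one for each prime. By \eqref{orth} its covariance matrix tends to the identity, and its cumulants of order at least three are $O(\LL^{-3/2})$. So its moments tend to those of $\gamma$. Every fixed polynomial in $\xi$ is short, and \eqref{transfer} gives the first part of (B). The second part follows from $\sum_{p\le y}|p^{-iu/\ell}-1|^2/p=o(1)$.

For $\Real z>0$ put
$$
\mathbf L(z)=\prod_p\prod_{\nu\le d}\bigl(1-\alpha_\nu(p)X(p)p^{-1/2-z/\ell}\bigr)^{-1},
$$
and define its real powers factor by factor. Fix real $\kappa_1,\kappa_2,\kappa_3$ with sum $\kappa_0$. For $\mathbf z=(z_1,z_2,z_3)$ with $r\le\Real z_\nu\le2$, write $[\mathbf z]=2+\sum|z_\nu|$ and
$$
U(\mathbf z)=\prod_\nu\mathbf L(z_\nu)^{\kappa_\nu}=U^\flat(\mathbf z)\,U^\sharp(\mathbf z).
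$$
Here $U^\flat$ contains the primes $p\le y$ and $U^\sharp$ the remaining primes. These two factors are independent. We write $\|\cdot\|_n$ for the $L^n$-norm of a random variable.

\begin{lemma}\label{model}
For each fixed $n\ge1$,
$$
\|U^\flat e^{-\kappa_0\mathbf P}\|_n\ll[\mathbf z]^C,\qquad\|U^\sharp\|_n\ll\LL^C.
$$
Suppose that $\kappa_0=0$. Then also $\|U^\sharp\|_n\ll[\mathbf z]^C$, and for fixed $\mathbf z,\mathbf z'$ we have $\|U^\flat(\mathbf z)-1\|_4\to0$ and
\begin{equation}\label{limit}
\E\,U^\sharp(\mathbf z)\overline{U^\sharp(\mathbf z')}\longrightarrow\prod_{\nu,\nu'}\bigl(z_\nu+\overline{z'_{\nu'}}\bigr)^{-\kappa_\nu\kappa_{\nu'}}.
\end{equation}
\end{lemma}

\begin{proof}
The factor of $U$ at $p$ is $\exp\bigl(\sum_{e\ge1}b_{p,e}X(p)^e\bigr)$, where
$$
b_{p,e}=\frac{\alpha_1(p)^e+\dots+\alpha_d(p)^e}{e\,p^{e/2}}\sum_\nu\kappa_\nu p^{-ez_\nu/\ell}.
$$
If $Y$ is centred and $|Y|\le\sigma\ll1$, then $\E|e^Y|^n=e^{O(\sigma^2)}$. For the exponent above we may take $\sigma\ll p^{-1/2-r/\ell}$. This shows that the products converge in every $L^n$. It also gives $\|U^\sharp\|_n\ll\LL^C$, since $\sum_{p>y}p^{-1-2r/\ell}\ll\log\LL$.

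Put $\epsilon_p=\min(1,[\mathbf z]\log p/\ell)$. After subtracting $\kappa_0\lambda(p)X(p)/\sqrt p$ from the exponent, we may take $\sigma\ll\epsilon_p/\sqrt p+|\kappa_0|/p$. The other two norm bounds follow from
$$
\sum_{p\le e^\ell}\epsilon_p^2/p\ll\log[\mathbf z],\qquad\sum_{p>e^\ell}p^{-1-2r/\ell}\ll1.
$$

Now let $\kappa_0=0$ and fix $\mathbf z,\mathbf z'$. Then $\sum_{p\le y}\epsilon_p^2/p\to0$, so $U^\flat\to1$ in probability. Its moments are bounded, so it converges in $L^4$.

The prime $p$ contributes the factor $1+b_{p,1}\overline{b'_{p,1}}+O(p^{-2})$ to the left side of \eqref{limit}. Hence that side equals
$$
\exp\Bigl(\sum_{p>y}\frac{|\lambda(p)|^2}p\,h\Bigl(\frac{\log p}\ell\Bigr)+o(1)\Bigr),\qquad h(x)=\sum_{\nu,\nu'}\kappa_\nu\kappa_{\nu'}e^{-(z_\nu+\overline{z'_{\nu'}})x}.
$$
We have $h(0)=0$. By \eqref{orth} and partial summation, the sum over $p$ tends to $\int_0^\infty h(x)\,dx/x$. Frullani's formula gives \eqref{limit}.
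\end{proof}

We separate variables in the mollifier by Fourier inversion, as is usual for smooth sieve weights (compare \cite[App.~D]{GT}). There is a Schwartz function $\tilde g$ with $g(x)=\int\tilde g(v)e^{-\omega x}dv$, where $\omega=1+iv$. For $\Real z>-1$ put
$$
\boldsymbol\eta(z)=\sum_n\frac{\beta^*(n)X(n)}{n^{1/2+z/\ell}}=\int\tilde g(v)\,\mathbf L(z+\omega)^{-1/2}dv,
$$
so that $\boldsymbol\eta=\boldsymbol\eta(0)$. With $z=r+iu$ we have $\hat\varphi(Ax)=\int\varphi_A(u-ir)e^{-zx}du$, and therefore
\begin{align}
\mathbf D_0&=\frac1{2\pi}\int\frac{\Psi(z)}zN^{z/\ell}\,\mathbf L(z)\,du,\label{rep0}\\
\mathbf D_1&=\int\varphi_A(u-ir)N^{z/\ell}\,\mathbf L(z)\,\boldsymbol\eta(z)\,\overline{\boldsymbol\eta(-\bar z)}\,du.\label{rep1}
\end{align}
All the kernels decay rapidly, and $|N^{z/\ell}|=N^{1/\log T}\le3$ for large $T$.

\begin{proof}[Proof of (C)]
Let $K=\lceil\LL^2\rceil$ and $G_\pm=(1\pm P/K)^K$. The sums $|G_\pm|^2$ are short, because $y^K=T^{o(1)}$. We have
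$$
|\mathbf G_\pm|\le|e^{\pm\mathbf P}|\exp(|\mathbf P|^2/2K).
$$
Since $\sum_{p\le y}|\lambda(p)|^2/p\ll\LL$, Hoeffding's inequality shows that the last factor has bounded $L^4$-norm. Apply the inequalities of Minkowski and H\"older, and Lemma \ref{model} with $\kappa_0=\pm1$. This gives
$$
\|\mathbf D_0\mathbf G_-\|_2+\|\boldsymbol\eta^2\mathbf G_+\|_2\ll\LL^C.
$$
By \eqref{transfer} and Chebyshev's inequality, with probability $1-o(1)$ we have $|D_0G_-|+|\eta^2G_+|\le\LL^{C+1}$ and $|P|\le\LL$. The last inequality implies $|G_\pm|\asymp e^{\pm\Real P}$ and $e^{\Real P}\ge1/\log T$. Now (C) follows from \eqref{afe}.
\end{proof}

\begin{proof}[Proof of (D) and (E)]
Let $D=D_0\eta^2$ or $D=D_1$, and take $(\kappa_\nu)=(1,-\frac12,-\frac12)$. By \eqref{rep0} and \eqref{rep1}, $|\mathbf D|^2$ is an integral of $U(\mathbf z)\overline{U(\mathbf z')}$ over $u,u',v_1,\dots,v_4$ against a rapidly decreasing kernel. The points are
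$$
\begin{array}{lll}
\mathbf z=(z,\omega_1,\omega_2),&\mathbf z'=(z',\omega_3,\omega_4)&\text{for }D_0\eta^2,\\[2pt]
\mathbf z=(z,\,z+\omega_1,\,-\bar z'+\omega_2),&\mathbf z'=(z',\,z'+\omega_3,\,-\bar z+\omega_4)&\text{for }D_1.
\end{array}
$$
We take expectations and then absolute values under the integral. Lemma \ref{model} justifies dominated convergence, uniformly in $t$. In the first case we get $\limsup\av{|D_0\eta^2|^2}\le C_1$, where $C_1$ depends only on $r,g,\varphi$.

In the second case put $\rho=z+\bar z'=2r+i(u-u')$. The limit \eqref{limit} has modulus
$$
\frac{|\rho+\omega_1|^{1/2}|\rho+\bar\omega_3|^{1/2}|\omega_2\omega_4|^{1/2}}
{|\rho|\,\bigl|(\rho+\omega_1+\bar\omega_3)(-\rho+\omega_2+\bar\omega_4)(\omega_1+\bar\omega_4)(\omega_2+\bar\omega_3)\bigr|^{1/4}}
\ll_r\frac{|\omega_1\omega_2\omega_3\omega_4|}{|\rho|^{1/2}}.
$$
Here we used $|\rho|\ge2r$ and the fact that the four brackets in the denominator have real part at least $1$. By \eqref{decay},
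$$
\iint|\varphi_A(u-ir)\varphi_A(u'-ir)|\,|u-u'|^{-1/2}du\,du'\ll_\varphi A^{-1/2}.
$$
After enlarging $C_1$, we obtain $\limsup\av{|D_1|^2}\le C_1A^{-1/2}$.

Next fix $u_0\in\mathbb R$ and a polynomial $F$ on $\mathbb R^m$ with $\int F\,d\gamma=0$, and put $G(t)=F(\xi(t-u_0/\ell))$. The variable $\mathbf G$ depends only on the primes $p\le y$, has bounded moments, and satisfies $\E\mathbf G\to0$. By Lemma \ref{model}, for fixed $\mathbf z,\mathbf z'$,
$$
\E\,\mathbf G\,U(\mathbf z)\overline{U(\mathbf z')}=\E\bigl(\mathbf G\,U^\flat(\mathbf z)\overline{U^\flat(\mathbf z')}\bigr)\cdot\E\bigl(U^\sharp(\mathbf z)\overline{U^\sharp(\mathbf z')}\bigr)\to0.
$$
The left side is always $O([\mathbf z]^C[\mathbf z']^C)$. Dominated convergence and \eqref{transfer} give $\av{G|D|^2}\to0$.

Consider the distribution of $\xi(t-u_0/\ell)$ weighted by $|D(t)|^2$. Along any sequence on which its total mass tends to a limit $M$, all its moments tend to those of $M\gamma$. So it converges weakly to $M\gamma$, and for closed $\mathcal D$
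\begin{equation}\label{indep}
\limsup\av{\mathbf 1_{\mathcal D}(\xi(t-u_0/\ell))\,|D(t)|^2}\le\gamma(\mathcal D)\limsup\av{|D|^2}.
\end{equation}
The case $D=D_1$, $u_0=0$ gives (E).

All these estimates are uniform under translations of $w$ by at most $1$. Change variables in \eqref{indep} with $D=D_0\eta^2$ and use \eqref{afe}. For fixed $u$ this gives
$$
\limsup\av{\mathbf 1_{\mathcal D}(\xi(t))f(t+u/\ell)^2}\le8C_1\gamma(\mathcal D).
$$
In the same way $\av{f(t+u/\ell)^2}\ll1$ uniformly for $|u|\le H$. The range $|u|>H$ contributes $o(1)$ to $M(t)$, by \eqref{decay} and the convexity bound. Integration against $\varphi_A(u)\,du$ proves (D).
\end{proof}

\begin{center}{\bf\Large 6. Estimation of the non-diagonal terms}\end{center}

It remains to prove Lemma \ref{mv}. In degree one we use exponential sums, as Karatsuba did in \cite{K84}. In degree two we use the spectral method of Selberg and Good (see \cite{Go} and \cite[Appendix]{Sa}), and we begin with what it requires. In this section $z=x+iy$ is a point of the upper half-plane.

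Let $f(z)=\sum\lambda(n)n^{(k-1)/2}e^{2\pi inz}$ be the newform, and put $F_a(z)=(ay)^{k/2}f(az)$. These functions are bounded uniformly in $a$. The product $\Phi=F_a\overline{F_b}$ is invariant under $\Gamma=\Gamma_0(qab)$ and decays rapidly at the cusps. Write its spectral expansion as
$$
\Phi={\rm const}+\int c_\varpi u_\varpi\,d\varpi.
$$
The integral stands for the sum over an orthonormal basis of Maass cusp forms together with the integrals of the Eisenstein series. The function $u_\varpi$ has eigenvalue $1/4+t_\varpi^2$, and for $h\ge1$ its $h$-th Fourier coefficient is $\rho_\varpi(h)\sqrt y\,K_{it_\varpi}(2\pi hy)$. By Selberg's bound, $t_\varpi$ is either real, or purely imaginary with $|t_\varpi|\le1/4$.

The large sieve of Deshouillers and Iwaniec \cite[Theorem 2]{DI} states that, for $S\ge1$ and $Y\ge1/2$, uniformly in the level,
\begin{equation}\label{ls}
\int_{|t_\varpi|\le S}\Bigl|\sum_{Y<h\le2Y}a_h\rho_\varpi(h)\Bigr|^2\frac{d\varpi}{\cosh\pi t_\varpi}\ll_\varepsilon(S^2+Y^{1+\varepsilon})\sum|a_h|^2.
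\end{equation}
The following bound is essentially due to Good (see also \cite{KS}). We include a proof because we need its dependence on $a$ and $b$.

\begin{lemma}\label{good}
For $S\ge1$ we have $\displaystyle\int_{|t_\varpi|\le S}|c_\varpi|^2\cosh(\pi t_\varpi)\,d\varpi\ll_f(ab)^2S^{2k}$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ act on functions of weight $\kappa$ as the Maass raising operator $iy\partial_x+y\partial_y+\kappa/2$. It satisfies the Leibniz rule. On an eigenfunction of weight $\kappa$ with eigenvalue $1/4+t^2$, it multiplies the square of the norm by $t^2+(\kappa+1)^2/4$. It annihilates $\overline{F_b}$, which has weight $-k$, so $\mathcal R^n\Phi=(\mathcal R^nF_a)\overline{F_b}$.

For $F_a$ we have $t^2=-(k-1)^2/4$, and $\Gamma$ has covolume $O((ab)^2)$. Parseval's identity therefore gives
$$
\int|c_\varpi|^2\prod_{0\le\nu<n}\bigl(t_\varpi^2+(\nu+\tfrac12)^2\bigr)d\varpi=\|\mathcal R^n\Phi\|^2\ll\|\mathcal R^nF_a\|^2\ll(ab)^2\,n!\,\Gamma(n+k).
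$$
Take $n=\lceil S^2\rceil$. Since $\cosh\pi t=\prod_{\nu\ge0}(1+t^2/(\nu+\frac12)^2)$, the product on the left is $\gg\Gamma(n+\frac12)^2\cosh\pi t_\varpi$ for $|t_\varpi|\le S$. Finally, $n!\,\Gamma(n+k)/\Gamma(n+\frac12)^2\ll n^k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mv}]
By symmetry it is enough to treat $an_1>bn_2$. Put
$$
h=an_1-bn_2,\qquad v=\frac{an_1+bn_2}h,\qquad\psi(v)=\log\frac{v+1}{v-1}=\log\frac{an_1}{bn_2}.
$$
Then $n_1=h(v+1)/2a$ and $n_2=h(v-1)/2b$. The average over $t$ equals $e^{-iT\psi(v)}$ times
$$
\int w(x)W_1(n_1,T+Hx)\overline{W_2(n_2,T+Hx)}\,e^{-iHx\psi(v)}dx.
$$
By integration by parts this integral is $O((1+H\psi(v))^{-B})$. For $v\ge2$ the same holds after any number of applications of $h\partial_h$ and $v\partial_v$. In particular the terms with $v\ll HT^{-\delta}$ are negligible.

Apply smooth partitions of unity in $h$ and $v$, and note that $(n_1n_2)^{-1/2}=2\sqrt{ab}/(h\sqrt{v^2-1})$. It suffices to prove that
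\begin{equation}\label{goal}
\Sigma:=\sum_{h\ge1}\ \sum_{an_1-bn_2=h}\lambda(n_1)\overline{\lambda(n_2)}\,e^{-iT\psi(v)}\,\Omega(h,v)\ll YVT^{-3\delta}.
\end{equation}
Here $\Omega$ is smooth, is supported in $[Y,2Y]\times[V,2V]$, and satisfies $(h\partial_h)^\nu(v\partial_v)^{\nu'}\Omega\ll1$. The parameters are powers of $\sqrt2$ with
$$
Y\ge1/2,\qquad V\ge HT^{-\delta},\qquad YV\ll T^{d/2+2\delta}.
$$
Below, the constants in the exponents $O(\delta)$ are absolute.

\medskip\noindent\emph{Degree one.}
Fix $h$ and split $an_1+bn_2$ into progressions $x_0+\Delta n$, where $\Delta=2qab$ and $0\le x_0<\Delta$. On each of them the conditions that $n_1,n_2$ be integers, and the value of $\lambda(n_1)\overline{\lambda(n_2)}$, do not depend on $n$. We have $n\asymp YV/\Delta$. Each derivative of the phase $-T\psi((x_0+\Delta n)/h)$ is asymptotic to the same derivative of $-2Th/(\Delta n)$. The first derivative has size $T\Delta/(YV^2)\gg T^{-4\delta}$.

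An exponent pair $(k,l)$ (see \cite[Ch.~3]{GK}) and partial summation therefore give
$$
\frac\Sigma{YV}\ll\frac{T^{O(\delta)}}V\Bigl(\frac T{YV^2}\Bigr)^k(YV)^l=T^{O(\delta)}\frac{T^k(YV)^{l-k}}{V^{1+k}}\ll T^{O(\delta)}\frac{T^{(k+l)/2}}{H^{1+k}}.
$$
This proves \eqref{goal} if $\theta>(k+l)/(2k+2)$ and $\delta$ is small. The van der Corput pair $(11/30,16/30)$ gives $27/82$.

\medskip\noindent\emph{Degree one, almost all $T$.}
Mellin inversion in $h$ and $v$ gives $\Sigma\ll\Sigma^*(T)$, where
$$
\Sigma^*(T)=\int_{\mathbb R^2}\Bigl|\sum_{h\in[Y,2Y],\ v\in[V,2V]}\lambda(n_1)\overline{\lambda(n_2)}\,h^{i\tau_1}v^{i\tau_2}(n_1/n_2)^{-iT}\Bigr|\frac{d\tau}{(1+|\tau|)^3}.
$$
This does not depend on the weights. There are $O(Y^2V/e^2)$ pairs in the sum with $(n_1,n_2)=e$, and each shares its ratio with at most $2e$ pairs. Distinct values of $\log(n_1/n_2)$ differ by $\gg(YV)^{-2}\gg T_1^{-1-4\delta}$. The mean value theorem for separated frequencies gives
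$$
\int_{T_1}^{2T_1}\Sigma^*(T)^2dT\ll T_1^{1+5\delta}Y^2V.
$$
Hence the set of $T$ for which $\Sigma^*(T)>YVT^{-3\delta}$ for some $a,b,Y,V$ has measure $\ll T_1^{1-\theta+O(\delta)}$. This is sufficient for small $\delta$.

\medskip\noindent\emph{Degree two.}
Put $K=1+T/V$. For small $\delta$ we have $V\ge T^{2/3}$, $K\ll T^{1/3}$ and $Y\ll T^{2\delta}K$.

Integrate the $h$-th Fourier coefficient of $\Phi$ against $y^{s-2}dy$, once by its definition and once by the spectral expansion. For $\Real s=2$ this gives
$$
\sum_{an_1-bn_2=h}\lambda(n_1)\overline{\lambda(n_2)}\,(1-v^{-2})^{\frac{k-1}2}v^{-s}=C_k\sqrt{\frac h{ab}}\int c_\varpi\rho_\varpi(h)\,\mathcal H(s,t_\varpi)\,d\varpi,
$$
where $C_k$ depends only on $k$ and
$$
\mathcal H(s,t)=\frac{2^s\,\Gamma\bigl(\frac{s-1/2+it}2\bigr)\Gamma\bigl(\frac{s-1/2-it}2\bigr)}{\Gamma(s+k-1)}.
$$
Let $\tilde\Omega(h,s)=\int e^{-iT\psi(v)}\Omega(h,v)(1-v^{-2})^{(1-k)/2}v^{s-1}dv$. Mellin inversion gives
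\begin{equation}\label{spec}
\Sigma=\frac{C_k}{\sqrt{ab}}\int c_\varpi\sum_h\rho_\varpi(h)\sqrt h\,\mathcal J(h,t_\varpi)\,d\varpi,\qquad
\mathcal J(h,t)=\frac1{2\pi i}\int_{(2)}\tilde\Omega(h,s)\mathcal H(s,t)\,ds.
\end{equation}
The interchanges are justified by \eqref{ls}, Lemma \ref{good} and Stirling's formula.

Write $s=\sigma+i\tau$. In the variable $\log v$, the phase of the integral defining $\tilde\Omega$ has second derivative of size $T/V$. We use the second derivative test or the trivial bound, and for $|\tau|\ge CK$ repeated integration by parts. The result is
$$
\tilde\Omega(h,s)\ll V^\sigma K^{-1/2}(1+|\tau|/K)^{-B}.
$$
The same bound holds for $h\partial_h\tilde\Omega$. So the following bounds for $\mathcal J$ also hold for $h\partial_h\mathcal J$.

If $|t|<1$, which includes the exceptional eigenvalues, move the line to $\sigma=7/8$. No pole is crossed, and there $\mathcal H\ll(1+|\tau|)^{-k}$. Hence
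$$
\mathcal J(h,t)\ll V^{7/8}K^{-1/2}\log T.
$$
If $|t|\ge1$, move the line to $\sigma=-1/2$. We cross the poles $s=1/2\pm it$, at which $\mathcal H$ has residues of size
$$
\ll|\Gamma(it)/\Gamma(k-\tfrac12+it)|\ll|t|^{1/2-k}.
$$
On the new line Stirling's formula gives
$$
\mathcal H(s,t)\ll\frac{(1+|\tau|)^{2-k}\,e^{-\frac\pi2\max(0,|t|-|\tau|)}}{(1+|\tau-t|)(1+|\tau+t|)}\ll|t|^{1-k}e^{-\max(0,|t|-|\tau|)}.
$$
Since $K^{3/2}\ll V$, we obtain
$$
\mathcal J(h,t)\ll\Bigl(\frac{V^{1/2}|t|^{1/2}}{K^{1/2}}+\frac{K^{1/2}|t|}{V^{1/2}}\Bigr)\frac{|t|^{-k}}{(1+|t|/K)^{B}}\ll\frac{V^{1/2}|t|^{-k}}{(1+|t|/K)^{B-1}}.
$$

In \eqref{spec} remove the factor $\sqrt h\,\mathcal J$ by partial summation, and then apply Cauchy's inequality, \eqref{ls} and Lemma \ref{good}. The range $|t_\varpi|<1$ contributes
$$
\ll T^{O(\delta)}Y^{3/2}V^{7/8}K^{-1/2}\ll T^{O(\delta)}YV^{7/8}.
$$
A dyadic range $|t_\varpi|\asymp S\ge1$ contributes
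$$
\ll T^{O(\delta)}YV^{1/2}(S+Y^{1/2})(1+S/K)^{1-B}.
$$
Summing over $S$, we find
$$
\frac\Sigma{YV}\ll T^{O(\delta)}\bigl(V^{-1/8}+KV^{-1/2}\bigr)\ll T^{O(\delta)}\bigl(H^{-1/8}+TH^{-3/2}\bigr).
$$
For $\theta>2/3$ and small $\delta$ this proves \eqref{goal}, and with it the lemma.
\end{proof}

\end{document}
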